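\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Kab}{K^{\mathrm{ab}}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\hh}{\hat h}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bx}{\mathbf{x}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}

\title{A polynomial relative Lehmer bound for all abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G50; Secondary 11G10, 11J95, 14K15}
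\keywords{relative Lehmer problem, N\'eron--Tate height, abelian extensions, Frobenius, interpolation determinant}

\begin{document}

\begin{abstract}
Let $A$ be an abelian variety of dimension $g$ over a number field $K$. We prove that a point of infinite order on $A$ has N\'eron--Tate height at least $cD^{-4g-1-\varepsilon}$, where $D$ is its degree over the maximal abelian extension $\Kab$ and $c>0$ does not depend on the point. As far as we know, a bound polynomial in this relative degree had been proved only under complex multiplication; for general $A$, Baker and Silverman treated the case $D=1$. For points in an extension of $\Kab$ of degree $D$ that is Galois over $K$, we obtain $cD^{-2-\varepsilon}$ in every dimension. The proofs need no lift of the Frobenius endomorphism. In its place we use an interpolation determinant on $A\times A$, which is $p$-adically small when its columns lie near the graph of Frobenius.
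\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Lehmer's problem asks whether a nonzero algebraic number of degree $d$, other than a root of unity, has height at least $c/d$. Dobrowolski \cite{Dob} proved a bound that implies $c\,d^{-1-\varepsilon}$. Laurent \cite{Lau} and David and Hindry \cite{DH} carried his method over to the N\'eron--Tate height on abelian varieties with complex multiplication (CM). For an arbitrary abelian variety of dimension $g$, Masser \cite{Mas} proved by a different method that the height of a point of infinite order is at least a fixed negative power of its degree. He later reduced the exponent to $2g+1+\varepsilon$; see Gaudron and R\'emond \cite{GR}.

In the \emph{relative} Lehmer problem the degree over the number field $K$ is replaced by the degree over its maximal abelian extension $\Kab$, which can be arbitrarily smaller. Amoroso and Dvornicich \cite{AD} proved a height gap in $\Q^{\mathrm{ab}}$, and Amoroso and Zannier \cite{AZ} proved the relative form of Dobrowolski's theorem. Ratazzi \cite{Rat} did the same for CM elliptic curves, and Carrizosa \cite{Car} obtained a relative bound for CM abelian varieties. These proofs use an endomorphism in characteristic zero that reduces to Frobenius. Without CM, Baker and Silverman \cite{BS}, after their work on elliptic curves \cite{Bak,Sil}, proved a height gap for the points defined over $\Kab$ itself; for dynamical heights over $\Kab$ see Ferraguti and Pagano \cite{FP}. We know of no bound in the literature that is polynomial in the degree over $\Kab$ and applies without CM.

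We prove such a bound for every abelian variety. In both theorems, $A$ is an abelian variety of dimension $g$ over a number field $K$, and $\hh$ is the N\'eron--Tate height of a symmetric ample line bundle $\cL$ on $A$.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is $c=c(A,K,\cL,\varepsilon)>0$ such that every $P\in A(\Kbar)$ of infinite order satisfies
\[
\hh(P)\ge c\,[\Kab(P):\Kab]^{-4g-1-\varepsilon}.
\]
\end{theorem}

For Galois extensions the exponent does not depend on the dimension.

\begin{theorem}\label{thm:galois}
For every $\varepsilon>0$ there is $c=c(A,K,\cL,\varepsilon)>0$ with the following property. If $M$ is a finite extension of $\Kab$ that is Galois over $K$, then every $P\in A(M)$ of infinite order satisfies
\[
\hh(P)\ge c\,[M:\Kab]^{-2-\varepsilon}.
\]
\end{theorem}

Thus the height gap over a finite Galois extension of $K$ is controlled by the order of the commutator subgroup of its Galois group alone. No condition on ramification or on the reduction of $A$ is imposed. Theorem~\ref{thm:main} settles the existence of a polynomial relative bound. It does not give the exponent $1/g$ expected for simple $A$; see Section~\ref{sec:results}.

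The proof compares Hadamard's inequality with the divisibility of a determinant that comes from a congruence for $p$-th powers. This is the method of Cantor and Straus \cite{CS}. In OpenAI's preprint on Landau--Siegel zeros \cite{OAI} it is applied with a number and its Frobenius conjugate treated as separate variables. We treat a point and its conjugate in the same way, but use no result of \cite{OAI}. A point $P$ of degree $D$ over $\Kab$ has a conjugate $P'$ such that, on average over the places above a fixed prime, either $(P,P')$ meets the graph of Frobenius or $P'-P$ meets the origin, with intersection number $\gg1/D$. The two cases are those of an unramified and a ramified prime, as in \cite{AD,AZ,BS}. Since $1/D$ is small, the determinant has to be estimated with canonical local heights, so that the error grows only like the logarithm of the degree of the forms.

Section~\ref{sec:det} estimates the determinant, and Section~\ref{sec:heights} turns the estimate into lower bounds for heights. Section~\ref{sec:cong} supplies the congruences, and Section~\ref{sec:torsion} deals with conjugates that differ by a torsion point. Section~\ref{sec:group} contains a lemma on finite groups, needed only for Theorem~\ref{thm:galois}. The theorems are proved in Section~\ref{sec:results}.

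\subsection*{Notation}
We put $G=\Gal(\Kbar/K)$ and $G'=\Gal(\Kbar/\Kab)$. For $P\in A(\Kbar)$ let $D(P)=[\Kab(P):\Kab]$, the size of the orbit $G'P$. The \emph{class} of $P$ is its image in $A(\Kbar)\otimes\Q$, and $G_P\subset G$ is the stabilizer of this class. The height $\hh$ extends to a $G$-invariant positive definite quadratic form on $A(\Kbar)\otimes\R$. For a place $w$ of a number field $F$, the absolute value $|\cdot|_w$ extends a standard one of $\Q$, $\|\cdot\|_w$ is the maximum norm, and $n_w=[F_w:\Q_w]/[F:\Q]$. If $w$ is finite, $\cO_w$ is the ring of integers of $F_w$. The valuation $v$ of $\overline\Q_p$ is normalized by $v(p)=1$. Constants, including those implied by $\ll$ and $\gg$, may depend on $A$, $K$, $\cL$, on the auxiliary primes and on an integer parameter $r$. They never depend on the points, on their fields of definition, or on the parameter $\mu$.

\section{An interpolation determinant}\label{sec:det}

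In proving the theorems we may replace $K$ by a finite extension $K_1$, and $M$ by $MK_1^{\mathrm{ab}}$: since $\Kab\subset K_1^{\mathrm{ab}}$, the relative degrees do not increase. So we may assume that there is an isogeny $(\phi_i)\colon A\to\prod A_i$ over $K$ with the $A_i$ geometrically simple. If $P$ has infinite order, so does some $\phi_i(P)$. This point is defined over $K(P)$, and its height is $\ll\hh(P)$. Hence it is enough to treat the $A_i$. After enlarging $K$ again and replacing $\cL$ by a power, we assume for the rest of the paper that
\begin{enumerate}
\item[(i)] $A$ is geometrically simple and all its endomorphisms are defined over $K$;
\item[(ii)] for every prime $p$, the image of $G$ in $\GL(V_pA)$ has connected Zariski closure, where $V_pA$ is the rational Tate module;
\item[(iii)] $\cL$ gives a projectively normal embedding $A\subset\mathbb P^n$.
\end{enumerate}
That (ii) holds over a finite extension is a theorem of Serre; see \cite[Prop.~6.14]{LP}.

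\subsection{Small sections}
Let $S=\bigoplus_jS_j$ be the homogeneous coordinate ring of $A$. By (iii) and the Riemann--Roch theorem, $\dim S_j=(n+1)j^g$ for $j\ge1$. As $[2]^*\cL\cong\cL^4$, duplication is given by forms $f=(f_0,\dots,f_n)$ of degree $4$ over $K$ without common zero on $A$.

By the Nullstellensatz there are numbers $c_u\ge0$, indexed by the places $u$ of $K$ and almost all zero, such that
$\bigl|\log\|f(\bx)\|_w-4\log\|\bx\|_w\bigr|\le c_u$ whenever $w\mid u$ and $\bx$ is a coordinate vector of a point of $A$. Hence the limit $\ell_w(\bx)=\lim_i4^{-i}\log\|f^i(\bx)\|_w$ exists, and
\begin{equation}\label{eq:local}
\bigl|\ell_w(\bx)-\log\|\bx\|_w\bigr|\le c_u,\qquad \ell_w(f(\bx))=4\ell_w(\bx),\qquad \hh(P)=\sum_wn_w\ell_w(\bx)
\end{equation}
if $\bx$ represents $P$. Also $\ell_w(a\bx)=\ell_w(\bx)+\log|a|_w$. Bases like the one in the next lemma were used by Looper \cite{Loo}.

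\begin{lemma}\label{lem:basis}
There is $j_0$ such that, for each $\Delta\ge1$, the space $S_\Delta$ has a basis of forms $s$ that satisfy
\[
\log|s(\bx)|_w\le\Delta\,\ell_w(\bx)+j_0(1+\log\Delta)\,c_u\qquad(w\mid u).
\]
Their coefficients lie in the ring generated by the coefficients of $f$.
\end{lemma}

\begin{proof}
The ring $S/(f_0,\dots,f_n)$ has finite dimension, so there is $j_0\ge3$ with $S_j=\sum_if_iS_{j-4}$ for $j>j_0$. Thus $S_\Delta$ is spanned by products $m_0\cdot(m\circ f)$, where $m_0$ and $m$ are monomials, $\deg m_0\le j_0$ and $\deg m\le\Delta/4$. Applying the same statement to $m$, and repeating, we see that $S_\Delta$ is spanned by products
\[
s=\prod_{0\le i\le\log\Delta/\log4}m_i\circ f^i,\qquad \deg m_i\le j_0,\qquad\sum_i4^i\deg m_i=\Delta,
\]
with monomials $m_i$. By \eqref{eq:local}, $\log|m_i(f^i(\bx))|_w\le(4^i\ell_w(\bx)+c_u)\deg m_i$. Sum over $i$, and choose a basis among these products.
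\end{proof}

\subsection{Proximity}
We call a prime $\mathfrak p$ of $K$ \emph{admissible} if $K_{\mathfrak p}=\Q_p$ with $p$ odd, the closure $\cA$ of $A$ in $\mathbb P^n_{\Z_p}$ is an abelian scheme, $f$ has $\mathfrak p$-integral coefficients, and $c_{\mathfrak p}=0$. There are infinitely many admissible primes. We fix one until the end of Section~\ref{sec:cong}.

Let $\pi$ be the Frobenius endomorphism of $\cA_{\Fp}$. On points with values in an $\Fp$-algebra it raises the coordinates to the $p$-th power. Let
\[
\Gamma_1=\{0\}\subset\cA_{\Fp},\qquad \Gamma_2=\{(x,\pi x)\}\subset\cA_{\Fp}^2 .
\]
For $\nu\in\{1,2\}$, $\Gamma_\nu$ is an abelian subvariety of codimension $g$ in $\cA^\nu_{\Fp}$.

Let $F/K$ be finite, let $X\subset A^\nu(F)$ be nonempty, and let $w\mid\mathfrak p$ be a place of $F$. The points of $X$ extend to $\cO_w$-points of $\cA^\nu$. Let $\varpi\in\cO_w$ be a divisor of $p$ of largest valuation such that every point of $X$ reduces modulo $\varpi$ to an element of $\Gamma_\nu(\cO_w/\varpi)$. We put
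\[
\lambda_w(X)=v(\varpi)\in[0,1],\qquad
\lambda(X)=\sum_{w\mid\mathfrak p}\frac{[F_w:\Q_p]}{[F:K]}\,\lambda_w(X).
\]
The weights in this sum add up to $1$. The \emph{proximity} $\lambda(X)$ does not change when $F$ is enlarged, when $X$ is replaced by a conjugate under $G$, or when $X$ is replaced by the group that it generates. It does not decrease when $X$ is replaced by a subset. We write $\lambda(R)$ for $\lambda(\{R\})$.

\subsection{The determinant inequality}
Embed $A^2$ by the Segre map, and let $\cM$ be the hyperplane bundle on $\cA^\nu$. On $A^2$, the functions $\hh$ and $\ell_w$ are the sums of those of the two factors. By a \emph{form of degree $\Delta$} on $A^\nu$ we mean an element of $S_\Delta^{\otimes\nu}\otimes\Kbar$.

\begin{proposition}\label{prop:det}
There are $c_1>0$ and $C_1\ge2$ with the following property. Let $0<\mu\le1/2$ and
\begin{equation}\label{eq:Delta}
\Delta=\bigl\lceil C_1\mu^{-1}\log(1/\mu)\bigr\rceil .
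\end{equation}
Let $\nu\in\{1,2\}$ and $X\subset A^\nu(F)$, and suppose that $\lambda(X)\ge\mu$ and that $\hh(R)\le c_1\mu$ for all $R\in X$. Then a nonzero form of degree $\Delta$ on $A^\nu$ vanishes on $X$.
\end{proposition}

\begin{proof}
Let $s_1,\dots,s_N$ be the basis of $S_\Delta^{\otimes\nu}$ obtained from Lemma~\ref{lem:basis}, so that $N=(n+1)^\nu\Delta^{\nu g}$. Suppose that the conclusion fails. Then there are $R_1,\dots,R_N\in X$, with coordinates $\bx_1,\dots,\bx_N$ in $F$, such that $\delta=\det(s_i(\bx_j))\ne0$. The number
\[
\delta_w=\log|\delta|_w-\Delta\sum_j\ell_w(\bx_j)
\]
does not depend on the choice of coordinates. By the product formula and \eqref{eq:local},
\begin{equation}\label{eq:product}
\sum_wn_w\delta_w=-\Delta\sum_j\hh(R_j)\ge-c_1\mu\Delta N .
\end{equation}
Lemma~\ref{lem:basis} gives $\delta_w\le\nu Nj_0(1+\log\Delta)c_u$ for finite $w\mid u$. For archimedean $w$, Hadamard's inequality adds $\frac12N\log N$ to this bound. Hence
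\begin{equation}\label{eq:away}
\sum_{w\nmid\mathfrak p}n_w\delta_w\le C_2N\log\Delta ,
\end{equation}
where $C_2$ does not depend on $c_1$ or $C_1$.

Let $\gamma=h^0(\Gamma_\nu,\cM)$ and $t=\lfloor(2\gamma)^{-1/g}\Delta\rfloor$. We take $C_1$ so large that $t\ge1$. We claim that
\begin{equation}\label{eq:padic}
\delta_w\le-\tfrac12\,tN\lambda_w(X)\log p\qquad(w\mid\mathfrak p).
\end{equation}
Choose coordinates of norm $1$ at $w$ on each factor. Then $\ell_w(\bx_j)=0$, the entries $s_i(\bx_j)$ are integral, and $\delta_w=-v(\delta)\log p$. So we may assume that $v(\varpi)=\lambda_w(X)$ is positive.

Let $\cI$ be the ideal sheaf of $Y=\Gamma_\nu\otimes_{\Fp}\cO_w/\varpi$ in $\cA^\nu_{\cO_w}$. The scheme $Y$ is an abelian subscheme of the divisor $\varpi=0$, with conormal sheaf $\cO_Y^g$. Thus $Y$ is regularly embedded in $\cA^\nu_{\cO_w}$, and $\cI/\cI^2$ is an extension of $\cO_Y^g$ by $\cO_Y$. Since $\cI^j/\cI^{j+1}=\operatorname{Sym}^j(\cI/\cI^2)$, the sheaf $\cO/\cI^t$ has a filtration with $\binom{t+g}{g+1}\le t^{g+1}$ quotients, all isomorphic to $\cO_Y$. By Riemann--Roch on $\Gamma_\nu$, the module $H^0(Y,\cM^\Delta)$ is free of rank $\gamma\Delta^{(\nu-1)g}$ over $\cO_w/\varpi$. It follows that
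\[
\frac{\operatorname{length}H^0(\cM^\Delta\otimes\cO/\cI^t)}{\operatorname{length}(\cO_w/\varpi)}
\le\gamma\,t^{g+1}\Delta^{(\nu-1)g}\le\tfrac12\,tN .
\]
Let $s_1',\dots,s_N'$ be a basis of the kernel of $\bigoplus_i\cO_ws_i\to H^0(\cM^\Delta\otimes\cO/\cI^t)$. By the last inequality, the matrix that expresses the $s_i'$ in terms of the $s_i$ has a determinant of valuation at most $\frac12tNv(\varpi)$. On the other hand, each $R_j$ pulls $\cI$ back into $\varpi\cO_w$, so $\varpi^t$ divides every $s_i'(\bx_j)$. Therefore $v(\delta)\ge tNv(\varpi)-\frac12tNv(\varpi)$, which is \eqref{eq:padic}.

We have $\sum_{w\mid\mathfrak p}n_w\lambda_w(X)\ge\mu/[K:\Q]$ and $t\ge\frac12(2\gamma)^{-1/g}\Delta$. So \eqref{eq:product}--\eqref{eq:padic} give
\[
c_2\mu\Delta\le C_2\log\Delta+c_1\mu\Delta
\]
with $c_2>0$ independent of $c_1$, $C_1$ and $\nu$. Take $c_1=c_2/2$. As $\mu\Delta\ge C_1\log(1/\mu)$ and $\log\Delta\le\log(2C_1)+2\log(1/\mu)$, this is impossible if $C_1$ is large enough.
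\end{proof}

\section{From the determinant to heights}\label{sec:heights}

We use Philippon's zero estimate without multiplicities.

\begin{lemma}[{\cite[Th\'eor\`eme~2.1]{Phi}}]\label{lem:zero}
Let $B$ be an abelian variety of dimension $b$ over $\Kbar$ with a fixed projective embedding. There is $C_0\ge1$ such that the following holds. Let $\Sigma\subset B(\Kbar)$ be finite with $0\in\Sigma$. Suppose that a form of degree $\Delta$ vanishes on the $b$-fold sum $\Sigma+\dots+\Sigma$ but not on $B$. Then there is an abelian subvariety $H\ne B$ with
\[
\bigl|(\Sigma+H)/H\bigr|\,\deg H\le C_0\,\Delta^{b-\dim H}.
\]
\end{lemma}

We fix $C_0$ valid for both $A$ and $A^2$. In this section $0<\mu\le1/2$, and $\Delta$ is given by \eqref{eq:Delta}.

\begin{proposition}\label{prop:origin}
Let $Q_1,\dots,Q_r\in A(\Kbar)$ be linearly independent over $\Z$, and suppose that $\lambda(\{Q_1,\dots,Q_r\})\ge\mu$. Then $\max_i\hh(Q_i)\gg\mu\Delta^{-2g/r}$.
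\end{proposition}

\begin{proof}
Put $a=\lceil(C_0\Delta^g)^{1/r}\rceil$ and $\Sigma=\{\sum a_iQ_i:0\le a_i\le a\}$, and let $X$ be the $g$-fold sum of $\Sigma$. We have $|\Sigma|>C_0\Delta^g$, and $0$ is the only proper abelian subvariety of $A$. By Lemma~\ref{lem:zero}, no nonzero form of degree $\Delta$ vanishes on $X$. Since $\lambda(X)\ge\mu$, Proposition~\ref{prop:det} shows that some point of $X$ has height greater than $c_1\mu$. Hence $(gra)^2\max_i\hh(Q_i)>c_1\mu$.
\end{proof}

\begin{proposition}\label{prop:graph}
Let $P\in A(\Kbar)$ have infinite order, let $\sigma\in G$, and suppose that $R=(P,\sigma P)$ satisfies $\lambda(R)\ge\mu$. Then $\hh(P)\gg\mu\Delta^{-4g}$.
\end{proposition}

\begin{proof}
Put $a=\lceil C_0\Delta^{2g}\rceil$ and $\Sigma=\{0,R,\dots,aR\}$. We have $\hh(R)=2\hh(P)$, so we may assume that $(2ga)^2\hh(R)\le c_1\mu$. By Proposition~\ref{prop:det}, a nonzero form of degree $\Delta$ vanishes on the $2g$-fold sum of $\Sigma$. Let $H\subset A^2$ be given by Lemma~\ref{lem:zero}. As $|\Sigma|>C_0\Delta^{2g}$, we have $H\ne0$, so $\dim H=g$ by (i). Moreover $\Sigma$ does not inject into $A^2/H$. Hence $R$ has finite order $m$ modulo $H$, and
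\begin{equation}\label{eq:mH}
m\deg H\le C_0\Delta^g .
\end{equation}
We shall find a small multiple of $P$ to which Proposition~\ref{prop:origin} applies.

Let $\iota_1,\iota_2\colon H\to A$ be the projections. The image of $\iota_1$ contains $mP\ne0$, so $\iota_1$ is an isogeny. Its degree is at most $\deg H$, because $\deg H=(\iota_1^*\cL\otimes\iota_2^*\cL)^g\ge(\iota_1^*\cL)^g$ as intersection numbers. Put $\theta=\iota_2\iota_1^{-1}\in\End(A)\otimes\Q$. By (i), $\theta$ and $H$ are defined over $K$, and $E=\Q(\theta)$ is a field.

In $A(\Kbar)\otimes\Q$ we have $\sigma P=\theta P$, hence $\sigma^jP=\theta^jP$ and $\hh(\theta^jP)=\hh(P)$ for all $j\ge0$. The map $x\mapsto xP$ is injective on $E$, so $x\mapsto\hh(xP)$ is a positive definite form on $E\otimes\R$. Thus the powers of $\theta$ are bounded in $E\otimes\R$, and every conjugate of $\theta$ has absolute value at most $1$.

The reduction of $\theta$ commutes with $\pi$, and by Weil's theorem the eigenvalues of $\pi$ have absolute value $\sqrt p$. The eigenvalues of $\theta-\pi$ are therefore nonzero, of absolute value at most $1+\sqrt p$. Being isogenous to $A$, the variety $H$ extends to an abelian scheme $\mathcal H$ over $\Z_p$, and $\iota_1,\iota_2$ extend to $\mathcal H$. We conclude that
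\[
\psi=\iota_2-\pi\iota_1=(\theta-\pi)\iota_1\colon\mathcal H_{\Fp}\longrightarrow\cA_{\Fp}
\]
is an isogeny of degree $e\le(1+\sqrt p)^{2g}\deg H$.

Let $w\mid\mathfrak p$ be a place of a field of definition of $R$, and let $v(\varpi)=\lambda_w(R)$. The point $mR$ extends to an $\cO_w$-point of $\mathcal H$, and its reduction modulo $\varpi$ lies in the group scheme $\ker\psi$. This group scheme is killed by $e$, so $emP$ reduces to $0$ modulo $\varpi$. Hence $\lambda(emP)\ge\mu$, and Proposition~\ref{prop:origin} with $r=1$ gives $(em)^2\hh(P)\gg\mu\Delta^{-2g}$. Finally, $em\ll\Delta^g$ by \eqref{eq:mH}.
\end{proof}

\section{Congruences between conjugates}\label{sec:cong}

Let $I\subset G/G'$ be the inertia group of $\mathfrak p$. For $F\subset\Kab$ the next lemma is the usual pair of congruences, as in \cite{AD,BS}. We pass to general $F$ by the argument of Tate in \cite[Ch.~IV, Prop.~3]{Ser}.

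\begin{lemma}\label{lem:cong}
Let $F/K$ be finite, $L=F\cap\Kab$ and $D=[F:L]=[F\Kab:\Kab]$.
\begin{enumerate}
\item[(a)] If $\mathfrak p$ is unramified in $L$, there is $\sigma\in G$ such that
\[
\lambda\bigl(\{(P,\sigma P):P\in A(F)\}\bigr)\ge1/D.
\]
\item[(b)] If $\mathfrak p$ is ramified in $L$, there is $\sigma\in G$, with image in $I$ and not the identity on $F$, such that
\[
\lambda\bigl(\{\sigma P-P:P\in A(F)\}\bigr)\ge1/(pD).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In case (a) put $\varpi_0=p$ and $\varphi(x)=x^p$. In case (b) put $\varpi_0=1-\zeta_p$ and $\varphi(x)=x$, where $\zeta_p$ is a primitive $p$-th root of unity. In both cases $\varphi$ induces a ring endomorphism of $\overline\Z_p/\varpi_0$. We first find $\tau\in\Gal(L/K)$, in the decomposition group of $\mathfrak p$, such that
\begin{equation}\label{eq:tau}
\tau x\equiv\varphi(x)\pmod{\varpi_0}
\end{equation}
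for the integers $x$ of every completion of $L$ above $\mathfrak p$. As $L/K$ is abelian, it suffices to check this in one completion.

In case (a) take the Frobenius element. In case (b), the local Kronecker--Weber theorem puts the completion in $\Q_p(\zeta)$ for a root of unity $\zeta$, which we choose of least order. This order is divisible by $p$, so $L\not\subset\Q_p(\zeta^p)$. Let $\tau\ne1$ be the restriction to $L$ of an automorphism of $\Q_p(\zeta)/\Q_p(\zeta^p)$. That automorphism multiplies $\zeta$ by a $p$-th root of unity, so it is the identity on $\Z_p[\zeta]/\varpi_0$. This gives \eqref{eq:tau}, and shows that $\tau$ lies in the inertia group.

Let $\sigma_0\in G$ extend $\tau$; in case (b) choose it with image in $I$. The $D$ embeddings of $F$ that extend $\tau$ are the restrictions of elements $\sigma_1,\dots,\sigma_D$ of $\sigma_0G'$. Let $X_j$ be the set in the statement for $\sigma=\sigma_j$. We show that
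\begin{equation}\label{eq:sum}
\sum_{j=1}^D\lambda_w(X_j)\ge v(\varpi_0)
\end{equation}
for every place $w\mid\mathfrak p$ of the normal closure of $F/K$. The lemma then follows by averaging over $w$, since $v(\varpi_0)$ is $1$ in case (a) and $1/(p-1)$ in case (b).

Embed $\Kbar$ in $\overline\Q_p$ according to $w$, and let $\widehat L\subset\widehat F$ be the closures of $L$ and $F$. By \cite[Ch.~III, Prop.~12]{Ser}, $\cO_{\widehat F}=\cO_{\widehat L}[\xi]$ for some $\xi$. Let $q$ be its minimal polynomial over $\widehat L$, and let $\iota$ run over the embeddings $\widehat F\to\overline\Q_p$ that extend the automorphism $\tau$ of $\widehat L$. By \eqref{eq:tau},
\[
\prod_\iota\bigl(\varphi(\xi)-\iota\xi\bigr)=q^\tau(\varphi(\xi))\equiv\varphi(q(\xi))=0\pmod{\varpi_0}.
\]
So the numbers $\lambda_\iota=\min\{v(\varpi_0),v(\varphi(\xi)-\iota\xi)\}$ add up to at least $v(\varpi_0)$. Again by \eqref{eq:tau}, $v(\iota x-\varphi(x))\ge\lambda_\iota$ for all $x\in\cO_{\widehat F}$. Applying this to coordinates of norm $1$ of the points of $A(F)$, we get $\lambda_w(X_j)\ge\lambda_\iota$ for the index $j$ with $\sigma_j|_F=\iota|_F$. Different $\iota$ give different $j$, because $F$ is dense in $\widehat F$. This proves \eqref{eq:sum}.
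\end{proof}

Case (b) gives information about heights only when $\sigma P-P$ has infinite order. We therefore call $P\in A(\Kbar)$ \emph{reduced at $\mathfrak p$} if $\lambda(\sigma P-P)=0$ whenever $\sigma\in G$ has image in $I$ and $\sigma P-P$ is a nonzero torsion point. The conjugates of a reduced point are reduced, since the preimage of $I$ is normal in $G$.

\begin{proposition}\label{prop:reduced}
If $P$ has infinite order and is reduced at $\mathfrak p$, and $D=D(P)$, then $\hh(P)\gg D^{-4g-1}(\log2D)^{-4g}$.
\end{proposition}

\begin{proof}
Put $\mu=1/(pD)$, so that $\Delta\ll D\log2D$, and apply Lemma~\ref{lem:cong} to $F=K(P)$. In case (a), Proposition~\ref{prop:graph} gives the bound. In case (b), the point $Q=\sigma P-P$ is nonzero and $\lambda(Q)\ge\mu$. As $P$ is reduced, $Q$ has infinite order. Proposition~\ref{prop:origin} then gives $4\hh(P)\ge\hh(Q)\gg\mu\Delta^{-2g}$.
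\end{proof}

\section{Torsion}\label{sec:torsion}

We show that a small multiple of a point becomes reduced after translation by a torsion point of $A(\Kab)$. For a prime $p$, let $W_p$ be the image of the space of $G'$-invariants of $V_pA$ in $V_pA/T_pA=A[p^\infty]$. It is a $G$-stable subgroup of $A(\Kab)$.

\subsection{Two bounds for torsion points}
The first bound is standard.

\begin{lemma}\label{lem:formal}
Let $\mathfrak p$ be admissible. A nonzero torsion point of $A(\overline\Q_p)$ that reduces to $0$ in $\cA(\overline{\mathbb F}_p)$ has order $p^j$ for some $j\ge1$. Its field of definition has ramification index at least $p^{j-1}(p-1)\ge2$ over $\Q_p$.
\end{lemma}

\begin{proof}
On the formal group of $\cA$, multiplication by an integer prime to $p$ is an automorphism. In coordinates $x=(x_1,\dots,x_g)$ we have $[p](x)=p\,a(x)+b(x_1^p,\dots,x_g^p)$, where $a$ and $b$ have coefficients in $\Z_p$, $a(x)=x+O(x^2)$ and $b(0)=0$. Put $v(x)=\min_iv(x_i)$. If $1/(p-1)<v(x)<\infty$, then $v([p]x)=v(x)+1$, so $x$ has infinite order. If $v(x)\le1/(p-1)$, then $v([p]x)\ge p\,v(x)$. For $x$ of order $p^j$ this gives $0<p^{j-1}v(x)\le1/(p-1)$.
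\end{proof}

\begin{lemma}\label{lem:exponent}
Let $p_1,\dots,p_r$ be distinct odd primes, and let $M$ be a finite extension of $\Kab$. The groups $A(M)[p_i^\infty]/W_{p_i}$ have finite exponents $m_i$, and $m_1\cdots m_r\ll[M:\Kab]$.
\end{lemma}

\begin{proof}
In the image of $G'$ in $\prod_i\GL(T_{p_i}A)$, consider the open subgroup of elements that are congruent to $1$ modulo $p_i$ in the $i$-th factor for every $i$. As a closed subgroup of a product of pro-$p_i$ groups, it is the product of its projections $\cG_i$.

Fix $i$, and write $p=p_i$, $T=T_pA$, $V=V_pA$ and $V_0=V^{G'}$. By (ii), the Zariski closure of the image of $G'$ in $\GL(V)$ is the derived group of a connected group, so it is connected. The group $\cG_i$ has finite index in this image and hence has the same closure. We can therefore choose finitely many $\gamma_j\in\cG_i$ whose common fixed space is $V_0$. The map $(\gamma_j-1)_j$ is injective on $V/V_0$. So there is $a\ge0$, independent of $M$, such that $p^ax\in W_p$ for every $x\in V/T$ that is fixed by all $\gamma_j$.

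Now let $x\in V/T$ be arbitrary, and let $p^e$ be the size of its $\cG_i$-orbit. Then each $\gamma_j^{p^e}$ fixes $x$. Since $p$ is odd and $\gamma_j\equiv1\pmod p$, the binomial theorem gives $\gamma_j^{p^e}-1=U_j\,p^e(\gamma_j-1)$ with $U_j\in\GL(T)$. Hence $p^ex$ is fixed by all $\gamma_j$, and the order of $x$ modulo $W_p$ is at most $p^a|\cG_ix|$.

Finally, for any points $x_i\in A(M)[p_i^\infty]$ we have
\[
\prod_i|\cG_ix_i|\le\bigl|G'(x_1+\dots+x_r)\bigr|\le[M:\Kab].\qedhere
\]
\end{proof}

\subsection{Passing to a reduced point}

\begin{lemma}\label{lem:trace}
Let $P$ have infinite order, let $D_1$ be the size of the $G'$-orbit of its class, and put $k=D(P)/D_1$. There is a point $P_1$ in the class of $kP$ such that $D(P_1)=D_1$ and $\sigma P_1\in A(\Kab(P_1))$ for all $\sigma\in G_{P_1}$.
\end{lemma}

\begin{proof}
The group $G_P\cap G'$ has index $D_1$ in $G'$, and the orbit of $P$ under it has $k$ elements. Let $P_1$ be their sum. It lies in the class of $kP$, so $G_{P_1}=G_P$, and the stabilizer of $P_1$ in $G'$ is exactly $G_P\cap G'$. This group is normal in $G_P$, so it also fixes $\sigma P_1$ for $\sigma\in G_P$.
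\end{proof}

\begin{proposition}\label{prop:reduce}
Let $\mathfrak p_1,\dots,\mathfrak p_r$ be admissible primes above distinct primes $p_1,\dots,p_r$. Let $M$ be an extension of $\Kab$ of degree $D$, and let $P$ be a point of infinite order with $\sigma P\in A(M)$ for all $\sigma\in G_P$. Then there are an index $i$, a positive integer $m\ll D^{2/r}$ and a torsion point $z\in A(\Kab)$ such that $mP-z$ is reduced at $\mathfrak p_i$.
\end{proposition}

\begin{proof}
Let $m_i$ be as in Lemma~\ref{lem:exponent}, and let $d_i$ be the largest power of $p_i$ dividing $D$. Since $\prod_im_id_i\ll D^2$, we can choose $i$ with $m=m_id_i\ll D^{2/r}$. Write $\mathfrak p=\mathfrak p_i$, $p=p_i$ and $W=W_p$.

For $\sigma\in G_P$, the point $\sigma P-P$ is a torsion point of $A(M)$. So the $p$-primary part $\kappa_0(\sigma)$ of $m_i(\sigma P-P)$ defines a locally constant cocycle $G_P\to W$. The group $G_P\cap G'$ acts trivially on $W$, so $\kappa_0$ is a homomorphism on it. This homomorphism vanishes on $\Gal(\Kbar/M)$, whose index divides $D$. Its image is thus killed by $d_i$. Hence $\kappa=d_i\kappa_0$ is a cocycle on the image $\overline G_P$ of $G_P$ in $G/G'$.

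Put $J=I\cap\overline G_P$, an open subgroup of $I$. By local class field theory $I$ is a quotient of $\Z_p^\times$, which is procyclic. Let $\rho$ be a topological generator of $J$. We claim that
\begin{equation}\label{eq:W}
W=W^I+(\rho-1)W .
\end{equation}
Fix a place of $\Kbar$ above $\mathfrak p$. Let $V_0=(V_pA)^{G'}$, and let $V_1$ be the kernel of the reduction map from $V_0$ to the rational $p$-adic Tate module of the group $\cA(\overline{\mathbb F}_p)$. Reduction is invariant under inertia, so $(\tau-1)V_0\subset V_1$ for all $\tau\in I$.

A nonzero vector of $V_1$ fixed by $\rho$ would give torsion points of unbounded order that reduce to $0$ and are defined over the fixed field of $J$ in $\Kab$. That field has finite ramification index $[I:J]$ at $\mathfrak p$, so this contradicts Lemma~\ref{lem:formal}. Thus $\rho-1$ is bijective on $V_1$, and $V_0=V_1\oplus\ker(\rho-1)$. For $x\in\ker(\rho-1)$ and $\tau\in I$, the vector $\tau x-x$ lies in both summands, so it is zero. Hence $V_0=V_0^I+(\rho-1)V_0$, and \eqref{eq:W} follows.

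Write $\kappa(\rho)=y+(\rho-1)z$ with $y\in W^I$ and $z\in W$, and put $P^*=mP-z$. The $p$-primary part $\kappa^*(\sigma)$ of $\sigma P^*-P^*$ is a cocycle on $\overline G_P$ with $\kappa^*(\rho)=y$. Therefore $\kappa^*(\rho^j)=jy$ for all $j\ge0$, and $\kappa^*(J)\subset W^I$.

Suppose that $\sigma\in G$ has image in $I$ and that $Q=\sigma P^*-P^*$ is a nonzero torsion point with $\lambda(Q)>0$. Then $\sigma\in G_P$, so the image of $\sigma$ lies in $J$. The point $Q$ reduces to $0$ at some place above $\mathfrak p$. By Lemma~\ref{lem:formal} it is $p$-primary, and $K(Q)$ is ramified at that place. But then $Q=\kappa^*(\sigma)\in W^I$, so $K(Q)$ is unramified above $\mathfrak p$. This contradiction shows that $P^*$ is reduced.
\end{proof}

\section{Linear transformations of small rank}\label{sec:group}

We use Minkowski's theorem that the finite subgroups of $\GL_b(\Q)$ have order bounded in terms of $b$. In this section the implied constants depend only on $r$.

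\begin{lemma}\label{lem:group}
Let $V$ be a $\Q$-vector space of finite dimension, and let $\cG\subset\GL(V)$ be a finite group whose commutator subgroup has order at most $D$. If $\sigma\in\cG$ and $\dim(\sigma-1)V\le r$, then $|\cG x|\ll D^{1/r}$ for every $x\in(\sigma-1)V$.
\end{lemma}

\begin{proof}
Decompose $V$ into irreducible summands. The element $\sigma$ acts nontrivially on at most $r$ of them, and $x$ has no component in the others. It therefore suffices to prove $|\cG x|\ll D^{1/j}$, with $j=r^2$, when $V$ is irreducible and $\sigma\ne1$. By Minkowski's theorem we may assume that $\dim V\ge2jr^3$.

Fix a rational $\cG$-invariant inner product. For $\rho\in\cG$ put $U_\rho=(\rho-1)V$, the orthogonal complement of the fixed space of $\rho$. For a subspace $U$, the $\rho$ with $U_\rho\subset U$ form a group that acts faithfully on $U$. Their number is thus bounded in terms of $\dim U$. Let $\mathcal C$ be the conjugacy class of $\sigma$. The centralizer of $\sigma$ preserves $U_\sigma$, so $|\cG x|\ll|\mathcal C|$.

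Write $\Pi_U$ for the orthogonal projection onto $U$, and let $\Pi$ be the mean of the $\Pi_{U_\rho}$ over $\rho\in\mathcal C$. It commutes with $\cG$. By Schur's lemma $\Q[\Pi]$ is a field, and since this field acts on $U_\sigma\ne0$, its degree is at most $r$. Hence every eigenvalue of $\Pi$ has multiplicity at least $(\dim V)/r$. As $\Pi$ is positive semidefinite with trace at most $r$, its eigenvalues are at most $r^2/\dim V$.

If $\dim U\le jr$, it follows that $\operatorname{tr}(\Pi_U\Pi)\le1/2$. The numbers $\operatorname{tr}(\Pi_U\Pi_{U_\rho})$ are nonnegative, and at least $1$ when $U\cap U_\rho\ne0$. So $U\cap U_\rho=0$ for at least half of the $\rho\in\mathcal C$. Consequently there are at least $(|\mathcal C|/2)^j$ tuples $(\rho_1,\dots,\rho_j)\in\mathcal C^j$ for which the sum of the $U_{\rho_i}$ is direct.

For such a tuple put $\rho=\rho_1\cdots\rho_j$. The identity
\[
\rho y-y=\sum_i(\rho_i-1)\rho_{i+1}\cdots\rho_j\,y
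\]
shows that a vector fixed by $\rho$ is fixed by $\rho_j,\dots,\rho_1$ in turn. So each $U_{\rho_i}$ lies in $U_\rho$, which has dimension at most $jr$. Thus each product $\rho$ comes from a bounded number of these tuples. All the products lie in one coset of the commutator subgroup, so $|\mathcal C|^j\ll D$.
\end{proof}

\section{Results and comparisons}\label{sec:results}

Given $\varepsilon$, we fix a large integer $r$, and admissible primes $\mathfrak p_1,\dots,\mathfrak p_r$ above distinct rational primes.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $D=D(P)$, and let $k$, $D_1=D/k$ and $P_1$ be as in Lemma~\ref{lem:trace}. Apply Proposition~\ref{prop:reduce} to $P_1$ and the field $\Kab(P_1)$. We obtain a point $P^*$ in the class of $kmP$, reduced at some $\mathfrak p_i$, with $m\ll D^{2/r}$ and $D(P^*)\le D_1$. By Proposition~\ref{prop:reduced},
\[
(km)^2\,\hh(P)=\hh(P^*)\gg(D/k)^{-4g-1}(\log2D)^{-4g}.
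\]
Hence $\hh(P)\gg D^{-4g-1-4/r}(\log2D)^{-4g}$, and it suffices to take $r>4/\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:galois}]
Put $D=[M:\Kab]$. All conjugates of $P$ lie in $A(M)$, so Proposition~\ref{prop:reduce} applies to $P$. At the cost of a factor $D^{4/r}$ in the height, we may assume that $P$ is reduced at $\mathfrak p=\mathfrak p_i$. Let $F\subset M$ be the normal closure of $K(P)/K$, and let $V\subset A(\Kbar)\otimes\Q$ be the span of the conjugates of $P$. Put $\mu=1/(pD)$, and let $\sigma$ be given by Lemma~\ref{lem:cong}.

In case (a) of that lemma put $\Theta=\Phi(\sigma)$, where $\Phi\in\Z[T]$ is the characteristic polynomial of $\pi$. Modulo the ideal that defines the proximity at a place $w$, the map $\sigma$ acts on $A(F)$ as $\pi$ does. Since $\Phi(\pi)=0$, we get $\lambda(\Theta A(F))\ge\mu$. In case (b) put $\Theta=\sigma-1$; the same inequality holds.

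Suppose first that $\dim\Theta V\ge r$. Choose conjugates $P_1,\dots,P_r$ of $P$ such that the points $\Theta P_j$ are independent. Their heights are $\ll\hh(P)$, so Proposition~\ref{prop:origin} gives
\[
\hh(P)\gg D^{-1}(D\log2D)^{-2g/r}.
\]

Suppose next that $\dim\Theta V<r$. We find $Q\in A(F)$ of infinite order, with $\hh(Q)\le4\hh(P)$, whose class has $\ll D^{1/r}$ conjugates. In case (a), $\Theta$ is invertible on $V$, because $\sigma$ has finite order on $V$ and no root of $\Phi$ is a root of unity. So $\dim V<r$, and by Minkowski's theorem we can take $Q=P$. In case (b), $\sigma$ moves some conjugate $P'$ of $P$, and we take $Q=\sigma P'-P'$. It has infinite order, since $P'$ is reduced and $\lambda(Q)>0$. The image of $G$ in $\GL(V)$ has a commutator subgroup of order at most $D$, so Lemma~\ref{lem:group} bounds the number of conjugates of the class of $Q$.

Lemma~\ref{lem:trace} now gives a point in the class of $kQ$, with $k\le D$, whose degree over $\Kab$ is $\ll D^{1/r}$. By Theorem~\ref{thm:main}, applied with $1$ in place of $\varepsilon$,
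\[
4D^2\,\hh(P)\ge k^2\,\hh(Q)\gg D^{-(4g+2)/r}.
\]
In both cases the theorem follows when $r$ is large.
\end{proof}

\subsection{Comparisons}

\emph{The expected exponent.} Let $A$ be simple, fix $Q$ of infinite order, and let $aP=Q$. Then $\hh(P)=\hh(Q)/a^2$ and $D(P)\le a^{2g}D(Q)$. So the exponent in Theorem~\ref{thm:main} cannot be lowered below $1/g$. Our exponent is far from this value, and under CM the bounds of \cite{Rat,Car} have much smaller exponents than ours. For general $A$, the reduction at the start of Section~\ref{sec:det} shows that $g$ may be replaced in Theorem~\ref{thm:main} by the largest dimension of a geometrically simple factor.

\emph{Masser.} Let $d=[K(P):K]$ and $D=D(P)$. Masser's bound is $d^{-2g-1-\varepsilon}$. Theorem~\ref{thm:main} improves on it whenever $d\ge D^2$, and it remains bounded away from zero when $d\to\infty$ with $D$ fixed. The exponent roughly doubles because our determinant lives on $A\times A$.

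\emph{Baker and Silverman.} The case $D=1$ of either theorem is the main result of \cite{BS}. At an unramified prime they work with the point $\Phi(\sigma)P$, as we do in the proof of Theorem~\ref{thm:galois}. This point involves $2g$ conjugates of $P$ besides $P$ itself. Without the Galois hypothesis each of them has up to $D$ possible values as the place varies. The graph of Frobenius involves only one further conjugate, and this is why the exponent in Theorem~\ref{thm:main} is linear in $g$.

\emph{Galateau and Mah\'e.} The use of many independent conjugates to lower the exponent in the Galois case goes back to Amoroso and David \cite{ADa} for tori. Galateau and Mah\'e \cite{GM} combined it with Masser's counting theorem on elliptic curves. Their bounds involve the order of the Galois group, whereas Theorem~\ref{thm:galois} involves only the order of its commutator subgroup.

\end{document}
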